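\documentclass[12pt]{amsart}
\usepackage{amsmath, amssymb, amsthm}
\usepackage{geometry}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{definition}[theorem]{Definition}
\newcommand{\HF}{\mathit{HF}}
\newcommand{\CF}{\mathit{CF}}
\newcommand{\red}{\mathrm{red}}
\newcommand{\F}{\mathbb{F}}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\HH}{\mathbb{H}}
\newcommand{\Rt}{\widetilde{\mathbb{R}}}
\newcommand{\Ht}{\widetilde{H}}
\newcommand{\K}{\mathcal{K}}
\newcommand{\fs}{\mathfrak{s}}
\newcommand{\ft}{\mathfrak{t}}
\newcommand{\res}{\operatorname{res}}
\newcommand{\tr}{\operatorname{tr}}

\begin{document}

\begin{abstract}
We show that the Heegaard Floer correction term constrains spin four-manifolds with arbitrarily large $b_2^+$. If a spin four-manifold $W$ has boundary a rational homology sphere $Y$, and $U^h$ annihilates $\HF_{\red}(Y)$, then
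\[-\sigma(W)/8 \le d(Y)/2 + (h+1)\,b_2^+(W).\]
This contains both the inequality of Fr{\o}yshov and Ozsv\'ath-Szab\'o for spin fillings and the 10/8 inequality. The coefficient $h+1$ is within one of being optimal. Since $h$ does not grow under connected sum, obstructions coming from $d$ survive a number of stabilizations that is linear in the number of summands. As applications, we extend the 10/8 inequality to all $L$-spaces, prove a version of Donaldson's inequality for closed indefinite manifolds, and obtain adjunction and genus bounds for knots in stabilized four-manifolds.
\end{abstract}

\title[Correction Terms and Stabilization]{Correction Terms and Stabilized Four-Manifolds}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\section{Introduction}

In \cite{OSd}, Ozsv\'ath and Szab\'o attached a rational number $d(Y,\fs)$ to each $\text{spin}^c$ rational homology sphere, and proved that it bounds the intersection form of any negative definite filling. Fr{\o}yshov's invariant \cite{Fro} plays the same part in Seiberg-Witten theory. For a spin filling $W$ with $b_2^+(W)=0$, the bound reads
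\begin{equation}\label{definite}
-\frac{\sigma(W)}{8}\le \frac{d(Y,\fs)}{2}.
\end{equation}
The argument breaks down after one stabilization by $S^2\times S^2$, because the cobordism map on $\HF^\infty$ then vanishes. (All manifolds in this paper are smooth and oriented. Floer groups and ordinary cohomology groups have coefficients in $\F=\Z/2$ unless we say otherwise.)

Conjugation symmetry recovers some of what is lost. In involutive Heegaard Floer homology \cite{HM}, a stabilization acts as multiplication by a variable $Q$ \cite{HHSZ}. Brass \cite{Brass} used this to construct invariants of closed spin four-manifolds that survive one stabilization. That paper asks how much adjunction information Floer theory retains after stabilizing, and obtains an adjunction result for $K3\#(S^2\times S^2)$.

These homological theories are soon exhausted. One has $Q^2=0$ in the involutive theory, and $Q^3=0$ in the $Pin(2)$-equivariant theory, which gives analogues of \eqref{definite} only for $b_2^+\le 2$ \cite{FLin}. For larger $b_2^+$ there are the $K$-theoretic extensions of Furuta's 10/8 theorem \cite{Furuta} due to Manolescu \cite{ManK}, Furuta-Li \cite{FL} and J.~Lin \cite{JLin}. Their error terms are invariants of the Seiberg-Witten Floer spectrum. They have been computed only in special families (see for instance \cite{DSS,Hak}), and they are not additive under connected sum.

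In this paper, we prove an inequality for all values of $b_2^+$ whose only three-dimensional input is ordinary Heegaard Floer homology. Define the \textit{torsion order}
\[h(Y,\fs):=\min\{k\ge 0 \mid U^k\cdot \HF_{\red}(Y,\fs)=0\}.\]

\begin{theorem}\label{main}
Let $W$ be a compact, connected spin four-manifold whose boundary is a rational homology sphere $Y$, and let $\fs$ be the induced spin structure on $Y$. Then
\[-\frac{\sigma(W)}{8}\le \frac{d(Y,\fs)}{2}+\big(h(Y,\fs)+1\big)\,b_2^+(W).\]
\end{theorem}

For $b_2^+(W)=0$ this is \eqref{definite}. For $Y=S^3$ it is the inequality $b_2\ge\frac{10}{8}|\sigma|$, and that inequality now extends to every $L$-space.

\begin{corollary}\label{Lspace}
In the situation of Theorem~\ref{main}, suppose that $\HF_{\red}(Y,\fs)=0$. Then
\[b_2(W)\ge \Big|\frac{10}{8}\sigma(W)+d(Y,\fs)\Big|.\]
\end{corollary}
\begin{proof}
Apply Theorem~\ref{main} to $W$ and to $-W$, and use $b_2=2b_2^+-\sigma$.
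\end{proof}

The dependence on the torsion order is necessary, and is essentially the right one.

\begin{proposition}\label{sharp}
For all $k,b\ge1$ there is a spin four-manifold $W$, bounded by a homology sphere $Y$, with $b_2^+(W)=b$, $h(Y)=k$ and
\[-\frac{\sigma(W)}{8}=\frac{d(Y)}{2}+k\,b.\]
\end{proposition}

The main source of applications is that $d$ is additive under connected sum, while $h$ does not grow. A nonzero correction term therefore cannot be cancelled in many summands at once by a few stabilizations.

\begin{theorem}\label{growth}
Let $Y$ be an integral homology sphere. Every spin four-manifold $W$ with boundary $\#^lY$ satisfies
\[b_2(W)\ge \frac{l\,|d(Y)|}{2h(Y)+3}.\]
The same lower bound holds for any $n$ such that $\#^lY$ embeds in $\#^n(S^2\times S^2)$.
\end{theorem}

For closed four-manifolds, the correction term cancels out. What remains interpolates between Donaldson's theorem \cite{Don} and the 10/8 inequality.

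\begin{theorem}\label{closed}
Let $X$ be a closed, connected four-manifold. Let $N\subset X$ be a compact, connected, codimension zero submanifold with $b_2^+(N)=0$, whose boundary is a rational homology sphere. Let $\ft$ be a $\text{spin}^c$ structure on $X$ which is induced by a spin structure on $X\setminus\operatorname{int}N$. Then
\[c_1(\ft)^2-\sigma(X)\le 8\big(h(\partial N,\ft|_{\partial N})+1\big)\,b_2^+(X).\]
\end{theorem}

We next turn to adjunction. Write $X^\circ$ for the complement of an open ball in a closed, connected four-manifold $X$. A properly embedded surface in $X^\circ$ is \textit{characteristic} if its class in $H_2(X^\circ,\partial X^\circ;\Z)\cong H_2(X;\Z)$ is dual mod $2$ to $w_2(X)$. For a knot $K$, let $V_0(K)$ be the usual concordance invariant, and let $h_0(K)$ be the torsion order of the large surgery complex $A_0^-(K)$. The next inequality requires no nonvanishing invariant of $X$.

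\begin{theorem}\label{disks}
If $K\subset\partial X^\circ$ bounds a characteristic disk $D\subset X^\circ$, then
\[V_0(K)+\frac{[D]^2-\sigma(X)}{8}\le\big(h_0(K)+1\big)\,b_2^+(X).\]
\end{theorem}

Finally, let $\Sigma(K)$ be the double branched cover of $K$, with its unique spin structure. Put
\[\epsilon(K):=\frac{d(\Sigma(K))}{2}+\frac{\sigma(K)}{8}.\]
This measures the difference between the Manolescu-Owens invariant \cite{MO} and the signature. The double cover of a surface of positive genus is usually indefinite, so \eqref{definite} says nothing about such surfaces. Theorem~\ref{main} does.

\begin{theorem}\label{genus}
Let $X$ be a closed spin four-manifold with $H_1(X;\Z)=0$. Every connected, null-homologous surface $S\subset X^\circ$ with boundary $\#^lK$ satisfies
\[g(S)\ge\frac{l\,|\epsilon(K)|}{2h(\Sigma(K))+2}-2b_2(X).\]
In particular, if $\epsilon(K)\neq0$, then the stable four-genus of $K$ is positive.
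\end{theorem}

\begin{corollary}\label{whitehead}
Let $J$ be the untwisted positive Whitehead double of the right-handed trefoil. The topologically slice knot $\#^lJ$ bounds no null-homologous disk in $(\#^n(S^2\times S^2))^\circ$ unless $n\ge l/4$.
\end{corollary}

We remark on related work and on the ideas we borrow. Embeddings in $\#^n(S^2\times S^2)$ were studied using the 10/8 theorem by Aceto-Golla-Larson \cite{AGL}. Stabilizing numbers of knots were studied by Conway-Nagel \cite{CN}, and by Konno-Miyazawa-Taniguchi \cite{KMT}, who obtained smooth lower bounds from real Floer $K$-theory. Daemi and Miller Eismeier \cite{DME} have obtained bounds for indefinite fillings from mod $2$ instanton homology. Torsion orders appear in the surgery obstruction of Hom-Karakurt-Lidman \cite{HKL}, and in the bounds on knot cobordisms of Juh\'asz-Miller-Zemke \cite{JMZ}.

Our proof replaces $Q$ by a $K$-theoretic Euler class, which is not nilpotent because its character at $j\in Pin(2)$ is nonzero. This observation goes back to Furuta \cite{Furuta} and Bryan \cite{Bryan}, and the restriction to the subgroup $\Z/4$ goes back to Crabb \cite{Crabb}. The new step is to lift the generator of the Floer homology tower to connective $K$-theory one stage at a time. Each obstruction is a torsion class, so each stage costs a controlled power of $U$. The number of stages needed depends only on $b_2^+(W)$.

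Two things are not proved here. We do not decide between the coefficients $h$ and $h+1$ when $h\geq1$. Also, our bounds depend on $W$ only through its boundary and its intersection form, so they do not address Wall's stabilization problem for closed simply connected manifolds.

\subsection{Outline of the Paper}
Sections 2 and 3 collect the results we use from Seiberg-Witten theory and Heegaard Floer theory. In section 4, we construct a tower of equivariant cohomology theories running from mod $2$ Borel cohomology toward $K$-theory. In section 5, we lift classes up this tower and prove Theorem~\ref{main}. Section 6 proves Proposition~\ref{sharp} and Theorems~\ref{growth} and~\ref{closed}. Section 7 proves the results on knots.

\section{Background on Seiberg-Witten Theory}

\subsection{Spaces of Type SWF}
Let $G=Pin(2)=S^1\cup jS^1\subset\HH$. It acts on $\HH$ by left multiplication, and on $\Rt=\mathbb{R}$ through the sign character of $G/S^1$. We write $S^V$ for the one-point compactification of a representation $V$. For a subgroup $H\subset G$, we write $\Ht^*_H$ for reduced Borel cohomology.

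\begin{definition}[\cite{ManK}]
A \textup{space of type SWF at level $m$} is a finite pointed $G$-CW complex $I$ with two properties. Its $S^1$-fixed set $I_0$ is $G$-homotopy equivalent to $S^{m\Rt}$, and $G$ acts freely on $I\setminus I_0$.
\end{definition}

The module $\Ht^*_{S^1}(I_0)$ is free over $H^*(BS^1)=\F[U]$ on the Thom class $\tau$, which has degree $m$. The relative group $H^*_{S^1}(I,I_0)$ is finite-dimensional. Therefore the restriction map
\[\Ht^*_{S^1}(I)\longrightarrow \Ht^*_{S^1}(I_0)\]
has kernel the $U$-torsion submodule, and has image $U^{\Delta}\F[U]\tau$ for some integer $\Delta=\Delta(I)\ge0$. Let $h(I)$ be the least $k\ge0$ such that $U^k$ annihilates the torsion submodule.

\subsection{The Floer Spectrum and the Relative Bauer-Furuta Map}
Let $(Y,\fs)$ be a spin rational homology sphere. Its Seiberg-Witten Floer spectrum \cite{Man03,ManK} is represented by a triple $(I,m,n)$. Here $I$ is of type SWF at level $m$, and $n\in\mathbb{Q}$. The triple stands for the formal desuspension of $I$ by $m\Rt\oplus n\HH$. One may suspend $I$ by $\Rt$ and increase $m$ by one, or suspend by $\HH$ and increase $n$ by one. In particular, we may take $m$ to be even.

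\begin{theorem}[Manolescu \cite{Man03,ManK}; see also \cite{Kh}]\label{BF}
Let $W$ be a compact, connected spin four-manifold with boundary $(Y,\fs)$ and $b_1(W)=0$. Put $b=b_2^+(W)$. For a sufficiently suspended representative $(I,m,n)$, the number $p=n-\sigma(W)/16$ is a nonnegative integer, and there is a pointed $G$-map
\[f: S^{m\Rt\oplus p\HH}\longrightarrow I\wedge S^{b\Rt}.\]
Under an equivalence $I_0\simeq S^{m\Rt}$, its restriction to $S^1$-fixed sets is homotopic to the standard inclusion $S^{m\Rt}\to S^{m\Rt}\wedge S^{b\Rt}$.
\end{theorem}

A further suspension by a trivial representation has no effect on any cohomological argument below, and we suppress it.

\section{Background on Heegaard Floer Theory}

\subsection{Correction Terms and Torsion Order}
For a $\text{spin}^c$ rational homology sphere, $\HF^+(Y,\fs)$ is the direct sum of $\HF_{\red}(Y,\fs)$ and a tower $\F[U,U^{-1}]/U\F[U]$. The lowest degree of the tower is $d(Y,\fs)$. The correction term is additive under connected sum and changes sign under orientation reversal. If $(N,\ft)$ is a filling of $(Y,\fs)$ with $b_2^+(N)=0$, then \cite[Theorem 9.6]{OSd} gives
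\begin{equation}\label{OSineq}
c_1(\ft)^2+b_2(N)\le 4d(Y,\fs).
\end{equation}

\begin{lemma}\label{kunneth}
We have $h(-Y,\fs)=h(Y,\fs)$ and
\[h(Y\#Y',\fs\#\fs')=\max\{h(Y,\fs),h(Y',\fs')\}.\]
\end{lemma}
\begin{proof}
Up to homotopy, $\CF^-(Y,\fs)$ is the direct sum of one copy of $\F[U]$ and finitely many complexes $C_k=(\F[U]\xrightarrow{U^k}\F[U])$. The largest exponent that occurs is $h(Y,\fs)$. Orientation reversal corresponds to dualizing, and connected sum corresponds to the tensor product over $\F[U]$ \cite{OSprop}. Ignoring gradings, $C_k$ is self-dual, and $C_k\otimes C_{k'}\cong C_k\oplus C_k$ for $k\le k'$.
\end{proof}

\subsection{Comparison with the Floer Spectrum}
Lidman and Manolescu \cite{LM} identify the $S^1$-equivariant homology of the Floer spectrum with monopole Floer homology. Kutluhan, Lee and Taubes \cite{KLT} identify the latter with $\HF^+$. The absolute gradings agree by \cite{CG,Ramos}. Together these results give an isomorphism of graded $\F[U]$-modules
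\[\Ht^{S^1}_{*+m+4n}(I)\cong \HF^+_*(Y,\fs).\]
Passing to graded duals, we obtain the following.

\begin{proposition}\label{compare}
If $(I,m,n)$ represents the Floer spectrum of $(Y,\fs)$, then $\Delta(I)-2n=d(Y,\fs)/2$ and $h(I)=h(Y,\fs)$.
\end{proposition}

\subsection{Surgeries on Knots}
We need two consequences of the surgery formulas. First, for all large odd $q$, the unique spin structure on $S^3_q(K)$ satisfies
\begin{equation}\label{large}
d(S^3_q(K))=\frac{q-1}{4}-2V_0(K),\qquad h(S^3_q(K))=h_0(K);
\end{equation}
see \cite{OSknot,NW}.

Second, let $A_s^{\red}(K)$ denote the torsion submodule of $H_*(A_s^-(K))$. By \cite{NW,Gai}, we have $d(S^3_{1/2}(K))=-2V_0(K)$ and
\begin{equation}\label{half}
\HF_{\red}(S^3_{1/2}(K))\cong \F[U]/U^{V_0}\ \oplus\ \bigoplus_{s\ge1}\big(\F[U]/U^{V_s}\big)^{4}\ \oplus\ \bigoplus_{s\in\Z}A_s^{\red}(K)^{2}.
\end{equation}
The sequence $V_s=V_s(K)$ is nonincreasing.

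\section{Construction of the Cohomology Theories}

\subsection{The Coefficient Ring}
Let $\Gamma=\langle j\rangle\cong\Z/4$, and let $L$ be the character of $\Gamma$ with $j\mapsto i$. As real representations of $\Gamma$,
\[\HH\cong L\oplus L,\qquad \Rt\oplus\Rt\cong L^{2},\]
where $L^2=L\otimes L$. We use these isomorphisms to regard both as complex representations.

Let $ku$ be connective complex $K$-theory. Its coefficient ring is $\Z[\beta]$, with $\beta$ in cohomological degree $-2$. We use the complex orientation whose formal group law is $u+v-\beta uv$. Let $y\in ku^2(B\Gamma)$ be the Euler class of $L$, and put
\[t=1-\beta y,\qquad w=y(1+t),\qquad \phi=1+t^2.\]
The Euler classes of $\HH$ and of $\Rt\oplus\Rt$ are then $y^2$ and $w$, respectively.

The Euler class of $L^4$, computed in $ku^*(BS^1)$, is $(1-t^4)/\beta=w\phi$. So the Gysin sequence of $B\Gamma\to BS^1$ gives the standard description
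\[A:=ku^*(B\Gamma)=\Z[\beta][[y]]/(w\phi).\]
This is a graded ring concentrated in even degrees, and we only consider homogeneous elements. Multiplication by $\beta$ is injective on $A$. This follows from the cofiber sequence $\Sigma^2ku\to ku\to H\Z$ and the vanishing of $H^{\mathrm{odd}}(B\Gamma;\Z)$.

Let $\pi=1-i$, a generator of the prime of $\Z[i]$ above $2$.

\begin{lemma}\label{character}
For each $N\ge1$, there is a ring homomorphism
\[\chi:A/(\beta^N,\phi)\longrightarrow\Z[i]/(\pi^N)\]
with $\chi(y)=1$ and $\chi(\beta)=\pi$. It has the following properties.
\begin{itemize}
\item[(1)] $\chi(w)$ is a unit multiple of $\pi$.
\item[(2)] If $\alpha$ has degree $-2k$ with $k\geq0$, then $\chi(\alpha)\in(\pi^k)$.
\item[(3)] If $c$ reduces to a power of $y$ in $A/(\beta,\phi)$, then $\chi(c)$ is a unit.
\end{itemize}
\end{lemma}
\begin{proof}
Modulo $\beta^N$, a homogeneous power series in $\beta$ and $y$ has only finitely many terms, so the substitution makes sense. It sends $t$ to $i$, and hence $\phi$ to $0$. Thus $\chi$ is well-defined.

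For (1), we have $\chi(w)=1+i=i\pi$. For (2), every monomial of degree $-2k$ is divisible by $\beta^k$. For (3), we have $\chi(c)\equiv1$ modulo $\pi$, and $\Z[i]/(\pi^N)$ is local with maximal ideal $(\pi)$.
\end{proof}

\subsection{A Tower of Theories}
The function spectrum $R=F(B\Gamma_+,ku)$ is a commutative ring spectrum with $\pi_{-*}R=A$. For a finite pointed $\Gamma$-CW complex $Z$, the spectrum
\[C(Z)=F(E\Gamma_+\wedge_\Gamma Z,\,ku)\]
is an $R$-module. Write $R/\beta^N$ and $R/\phi$ for the cofibers of multiplication by these elements on $R$.

\begin{definition}
For $N\ge1$, let
\[\K_N^*(Z):=\pi_{-*}\big(C(Z)\wedge_R R/\beta^N\wedge_R R/\phi\big).\]
\end{definition}

Each $\K_N^*$ is a reduced cohomology theory with values in graded $A$-modules. We will not need a ring structure on it.

\begin{lemma}\label{tower}
The theories $\K_N^*$ have the following properties, naturally in $Z$.
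\begin{itemize}
\item[(1)] For a complex representation $V$ of dimension $k$, there is a Thom isomorphism $\K_N^*(Z)\cong\K_N^{*+2k}(Z\wedge S^V)$. Its composition with restriction along $Z\to Z\wedge S^V$ is multiplication by the Euler class of $V$.
\item[(2)] There is an $A$-linear long exact sequence
\[\cdots\to\K_1^{*+2N}(Z)\to\K_{N+1}^*(Z)\to\K_N^*(Z)\xrightarrow{\ \partial\ }\K_1^{*+2N+1}(Z)\to\cdots\]
\item[(3)] $\K_1^*(Z)=\Ht^*_\Gamma(Z)$, with $y$ acting as the mod $2$ Euler class of $L$.
\item[(4)] The even part of $\K_N^*(S^0)$ is $A/(\beta^N,\phi)$. The map $\partial$ vanishes on it.
\end{itemize}
\end{lemma}
\begin{proof}
The Thom isomorphism in $ku$-theory is an equivalence of $R$-modules, and this gives (1). The cofiber sequence $\Sigma^{2N}R/\beta\to R/\beta^{N+1}\to R/\beta^N$ gives (2).

For (3), note that $C(Z)\wedge_RR/\beta=F(E\Gamma_+\wedge_\Gamma Z,H\Z)$. The ring $R$ acts on this spectrum through $F(B\Gamma_+,H\Z)$. The image of $\phi$ in $H^0(B\Gamma;\Z)$ is $2$, so the cofiber of $\phi$ computes mod $2$ Borel cohomology.

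For (4), recall that $\beta$ acts injectively on $A$. Hence $\pi_{-*}(R/\beta^N)=A/\beta^N$, which is concentrated in even degrees. After taking the cofiber of $\phi$, the cokernel of $\phi$ appears in even degrees and its kernel appears in odd degrees. The map $A/(\beta^{N+1},\phi)\to A/(\beta^N,\phi)$ is onto, so $\partial$ vanishes in even degrees by exactness.
\end{proof}

\section{Proof of the Main Inequality}

Throughout subsections 5.1--5.3, $I$ is a space of type SWF at an even level $m$, with $\Delta=\Delta(I)$ and $h=h(I)$. We identify $\K_N^{*+m}(I_0)$ with $\K_N^*(S^0)$ by the Thom isomorphism.

\subsection{Torsion in Borel Cohomology}
Let $\Gamma_0=\{\pm1\}=\Gamma\cap S^1$. We have
\[H^*(B\Gamma)=\F[y,a]/(a^2),\qquad H^*(B\Gamma_0)=\F[x],\]
where $a$ and $x$ have degree one. On restriction to $\Gamma_0$, the class $a$ maps to zero, while both $y$ and $U$ map to $x^2$. The double cover $B\Gamma_0\to B\Gamma$ gives an $\F[y]$-linear exact sequence
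\begin{equation}\label{gysin}
\Ht^{*-1}_\Gamma(I)\xrightarrow{\ a\ }\Ht^*_\Gamma(I)\xrightarrow{\res}\Ht^*_{\Gamma_0}(I)\xrightarrow{\ \tr\ }\Ht^*_\Gamma(I).
\end{equation}
It is compatible with the corresponding sequence for $I_0$.

Call a class in $\Ht^*_\Gamma(I)$ or $\Ht^*_{\Gamma_0}(I)$ \textit{torsion} if it is annihilated by a power of $y$. A class is torsion if and only if it restricts to zero on $I_0$. Indeed, for both groups, the Borel cohomology of $(I,I_0)$ is finite-dimensional, and that of $I_0$ is free over $\F[y]$.

\begin{lemma}\label{torsion}
Every torsion class in $\Ht^*_{\Gamma_0}(I)$ is annihilated by $y^h$. Every torsion class in $\Ht^*_\Gamma(I)$ is annihilated by $y^{2h}$.
\end{lemma}
\begin{proof}
The Borel construction for $\Gamma_0$ is a circle bundle over the Borel construction for $S^1$. The class $x$ restricts to a generator on each fiber. By the Leray-Hirsch theorem,
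\[\Ht^*_{\Gamma_0}(I)\cong\Ht^*_{S^1}(I)\oplus x\cdot\Ht^*_{S^1}(I),\]
with $y$ acting as $U$. This proves the first statement.

Now let $\zeta\in\Ht^*_\Gamma(I)$ be torsion. Then $\res(y^h\zeta)=0$, so by \eqref{gysin} we can write $y^h\zeta=a\eta$. The restriction of $\eta$ to $I_0$ is annihilated by $a$. Since $\Ht^*_\Gamma(I_0)$ is free over $\F[y,a]/(a^2)$, this restriction is a multiple of $a$. Hence $\res\eta$ vanishes on $I_0$, so it is torsion.

By the first statement and \eqref{gysin}, we can write $y^h\eta=a\eta'$. Therefore $y^{2h}\zeta=a^2\eta'=0$.
\end{proof}

\subsection{Lifting the Generator of the Tower}

\begin{proposition}\label{lift}
Let $N\ge1$ and $s=\Delta+2hN$. There is a class $\xi_N\in\K_N^{m+2s}(I)$ whose restriction to $I_0$ is an element $c_N\in A/(\beta^N,\phi)$ that reduces to $y^s$ in $A/(\beta,\phi)$.
\end{proposition}
\begin{proof}
We use induction on $N$. By the definition of $\Delta$, some class in $\Ht^{m+2\Delta}_{S^1}(I)$ restricts to $U^\Delta\tau$ on $I_0$. Let $\eta\in\Ht^{m+2\Delta}_{\Gamma_0}(I)$ be its image.

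On $I_0$, the class $\eta$ equals $\res(y^\Delta\tau)$. Since $\tr\circ\res=0$, the class $\tr\eta$ vanishes on $I_0$ and is therefore torsion. Lemma~\ref{torsion} gives $\tr(y^{2h}\eta)=0$. By \eqref{gysin}, there is a class
\[\xi_1\in\Ht^{m+2\Delta+4h}_\Gamma(I)=\K_1^{m+2\Delta+4h}(I)\]
with $\res\xi_1=y^{2h}\eta$. The restriction of $\xi_1$ to $I_0$ is a nonzero element of $H^{2\Delta+4h}(B\Gamma)$, so it equals $y^{\Delta+2h}$. This is the case $N=1$.

Suppose that $\xi_N$ has been constructed, and consider $\partial\xi_N\in\K_1^*(I)=\Ht^*_\Gamma(I)$. Its restriction to $I_0$ is $\partial c_N$. This vanishes by Lemma~\ref{tower}(4), since $c_N$ has even degree. Thus $\partial\xi_N$ is torsion, and Lemma~\ref{torsion} gives
\[\partial(y^{2h}\xi_N)=y^{2h}\partial\xi_N=0.\]
By Lemma~\ref{tower}(2), the class $y^{2h}\xi_N$ lifts to a class $\xi_{N+1}\in\K^*_{N+1}(I)$. The restriction of $\xi_{N+1}$ to $I_0$ lifts $y^{2h}c_N$, so it has the required form.
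\end{proof}

\subsection{A Borsuk-Ulam Inequality}

\begin{proposition}\label{BU}
Let $b\ge0$ be even. Suppose that $f:S^{m\Rt\oplus p\HH}\to I\wedge S^{b\Rt}$ is a pointed $G$-map whose restriction to $S^1$-fixed sets is homotopic to the standard inclusion. Then
\[2p\le\Delta+(h+1)\,b+2h.\]
\end{proposition}
\begin{proof}
Take $N=b/2+1$ and $s=\Delta+2hN=\Delta+h(b+2)$. Let $\xi_N$ and $c_N$ be as in Proposition~\ref{lift}. Let
\[\xi'\in\K_N^{m+2s+b}(I\wedge S^{b\Rt})\]
be the image of $\xi_N$ under the Thom isomorphism. Under the Thom isomorphism for $m\Rt\oplus p\HH$, the class $f^*\xi'$ corresponds to an element
\[\alpha\in A/(\beta^N,\phi),\qquad\deg\alpha=2s+b-4p.\]

We compute the restriction of $f^*\xi'$ to $S^{m\Rt}$ in two ways, using Lemma~\ref{tower}(1). Restricting within the domain of $f$ multiplies $\alpha$ by the Euler class $y^{2p}$ of $p\HH$. On the other hand, the hypothesis on $f$ shows that the restriction equals $c_N$ times the Euler class $w^{b/2}$ of $b\Rt$. Hence
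\[y^{2p}\alpha=w^{b/2}c_N\quad\text{in }A/(\beta^N,\phi).\]

Apply $\chi$. By Lemma~\ref{character}(1) and (3), $\chi(\alpha)$ is a unit multiple of $\pi^{b/2}$ in $\Z[i]/(\pi^{b/2+1})$. In particular, it is nonzero. By Lemma~\ref{character}(2), this forces $\deg\alpha\ge-b$. Therefore
\[2p\le s+b=\Delta+(h+1)b+2h.\qedhere\]
\end{proof}

\subsection{Removing the Error Term}
Since the torsion order does not grow under connected sum, the standard tensor power trick removes the term $2h$.

\begingroup
\def\thetheorem{\ref{main}}
\begin{theorem}
Let $W$ be a compact, connected spin four-manifold whose boundary is a rational homology sphere $Y$, and let $\fs$ be the induced spin structure on $Y$. Then
\[-\frac{\sigma(W)}{8}\le \frac{d(Y,\fs)}{2}+\big(h(Y,\fs)+1\big)\,b_2^+(W).\]
\end{theorem}
\addtocounter{theorem}{-1}
\endgroup
\begin{proof}
Perform surgery on loops representing a basis of $H_1(W;\mathbb{Q})$, with framings for which the spin structure extends. This changes neither the boundary nor $b_2^\pm$. So we may assume that $b_1(W)=0$. Write $d=d(Y,\fs)$, $h=h(Y,\fs)$ and $b=b_2^+(W)$.

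Suppose first that $b$ is even. Apply Proposition~\ref{BU} to the map of Theorem~\ref{BF}, taking $m$ even. We have $2p=2n-\sigma(W)/8$. Proposition~\ref{compare} gives $\Delta(I)=2n+d/2$ and $h(I)=h$. Hence
\begin{equation}\label{weak}
-\frac{\sigma(W)}{8}\le\frac d2+(h+1)b+2h.
\end{equation}

For general $b$, let $l$ be a positive even integer, and apply \eqref{weak} to the boundary connected sum of $l$ copies of $W$. The signature, $b_2^+$ and the correction term are each multiplied by $l$. By Lemma~\ref{kunneth}, the torsion order of the boundary is still $h$. Dividing by $l$, we find that
\[-\frac{\sigma(W)}{8}\le\frac d2+(h+1)b+\frac{2h}{l}.\]
Letting $l\to\infty$ completes the proof.
\end{proof}

\begin{corollary}\label{cobordism}
Let $W$ be a connected spin cobordism from $(Y_0,\fs_0)$ to $(Y_1,\fs_1)$, where both ends are rational homology spheres. Put $h=\max_i h(Y_i,\fs_i)$. Then
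\[-(h+1)\,b_2^-(W)\ \le\ \frac{d(Y_0,\fs_0)-d(Y_1,\fs_1)}{2}-\frac{\sigma(W)}{8}\ \le\ (h+1)\,b_2^+(W).\]
\end{corollary}
\begin{proof}
Remove a neighborhood of an arc joining the two ends. This gives a spin filling of $-Y_0\#Y_1$ with the same intersection form. Apply Theorem~\ref{main} to both orientations of this filling, and use Lemma~\ref{kunneth}.
\end{proof}

\section{Applications to Stabilized Four-Manifolds}

\subsection{Sharpness}
\begin{proof}[Proof of Proposition~\ref{sharp}]
Let $K=T_{2,4k+1}$. This is an $L$-space knot with $V_0(K)=k$, so every $A_s^{\red}(K)$ vanishes. By \eqref{half}, the homology sphere $Y_k=S^3_{1/2}(K)$ has $d(Y_k)=-2k$ and $h(Y_k)=k$.

Attach two-handles to $B^4$ along $K$ with framing $0$, and along a meridian of $K$ with framing $-2$. The result $W_k$ has boundary $Y_k$. It is spin, with $\sigma(W_k)=0$ and $b_2^+(W_k)=1$. The boundary connected sum of $b$ copies of $W_k$ has the required properties.
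\end{proof}

\subsection{Fillings and Embeddings of Connected Sums}
\begin{proof}[Proof of Theorem~\ref{growth}]
We may assume that $W$ is connected. The boundary $\#^lY$ has correction term $l\,d(Y)$ and torsion order $h(Y)$. Theorem~\ref{main}, applied to both orientations of $W$, gives
\[\frac{l\,|d(Y)|}{2}\le\frac{|\sigma(W)|}{8}+(h(Y)+1)\,b_2(W)\le\Big(h(Y)+\frac98\Big)b_2(W).\]
This implies the first statement.

An embedded copy of $\#^lY$ separates $\#^n(S^2\times S^2)$ into two spin pieces whose second Betti numbers add up to $2n$. One of the pieces has $b_2\le n$. The first statement applies to that piece, after reversing its orientation if necessary.
\end{proof}

\subsection{Closed Four-Manifolds}
\begin{proof}[Proof of Theorem~\ref{closed}]
Let $Y=\partial N$, $\fs=\ft|_Y$ and $W=X\setminus\operatorname{int}N$. Since $Y$ is a rational homology sphere, the rational intersection form of $X$ is the direct sum of those of $N$ and $W$. Thus
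\[b_2^+(W)=b_2^+(X),\qquad\sigma(X)=\sigma(W)-b_2(N).\]
Also, $c_1(\ft)$ vanishes on $W$, so $c_1(\ft)^2=c_1(\ft|_N)^2$.

By \eqref{OSineq}, we have
\[c_1(\ft)^2+b_2(N)\le4d(Y,\fs).\]
Theorem~\ref{main}, applied to the filling $W$ of $-Y$, gives
\[-\sigma(W)\le-4d(Y,\fs)+8\big(h(Y,\fs)+1\big)\,b_2^+(X).\]
Adding these two inequalities proves the theorem.
\end{proof}

\section{Stable Adjunction for Knots}

\subsection{Characteristic Disks}
\begingroup
\def\thetheorem{\ref{disks}}
\begin{theorem}
If $K\subset\partial X^\circ$ bounds a characteristic disk $D\subset X^\circ$, then
\[V_0(K)+\frac{[D]^2-\sigma(X)}{8}\le\big(h_0(K)+1\big)\,b_2^+(X).\]
\end{theorem}
\addtocounter{theorem}{-1}
\endgroup
\begin{proof}
Choose an odd integer $q>0$ so large that \eqref{large} holds and $q':=q+[D]^2$ is positive. Let $Z$ be obtained from $X^\circ$ by attaching a two-handle along $K$ with framing $q$. It is the connected sum of $X$ with the trace of $q$-surgery on $K$.

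The union of $D$ with the core of the handle is a sphere $S\subset Z$ of square $q'$. Because $D$ is characteristic, $S$ is dual mod $2$ to $w_2(Z)$. The complement $W$ of a tubular neighborhood of $S$ is therefore spin. It is a cobordism from the lens space $S^3_{q'}(O)$ to $S^3_q(K)$, where $O$ is the unknot. It satisfies
\[\sigma(W)=\sigma(X),\qquad b_2^+(W)=b_2^+(X).\]

Fix a spin structure on $W$. Since $q$ is odd, $Z$ is not spin. So the induced spin structure on $S^3_{q'}(O)$ does not extend over the neighborhood of $S$. There is exactly one such spin structure on the lens space, and its correction term is $(q'-1)/4$ \cite{OSd}. The lens space has torsion order zero.

Corollary~\ref{cobordism} and \eqref{large} now give
\[\frac{q'-1}{8}-\Big(\frac{q-1}{8}-V_0(K)\Big)-\frac{\sigma(X)}{8}\le\big(h_0(K)+1\big)\,b_2^+(X).\]
This is the claimed inequality.
\end{proof}

\subsection{Surfaces of Arbitrary Genus}
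\begin{proof}[Proof of Theorem~\ref{genus}]
Let $\widetilde X$ be the double cover of $X^\circ$ branched along $S$. Its boundary is $\#^l\Sigma(K)$.

Since $S$ is null-homologous, it is the transverse zero set of a function $u:X^\circ\to\mathbb{C}$. We may identify $\widetilde X$ with $\{z^2=u\}\subset X^\circ\times\mathbb{C}$. This submanifold has trivial normal bundle, so $\widetilde X$ is spin. The standard formulas for branched covers \cite{Gil} give
\[b_2(\widetilde X)=2b_2(X)+2g(S),\qquad\sigma(\widetilde X)=2\sigma(X)+l\,\sigma(K).\]

Put $h=h(\Sigma(K))$. By Lemma~\ref{kunneth}, this is also the torsion order of $\#^l\Sigma(K)$. Theorem~\ref{main}, applied to both orientations of $\widetilde X$, gives
\[\Big|\,l\,\epsilon(K)+\frac{\sigma(X)}{4}\Big|\le(h+1)\,b_2(\widetilde X)=(2h+2)\big(b_2(X)+g(S)\big).\]
The theorem follows, since $|\sigma(X)|\le b_2(X)$. For its last statement, take $X=S^4$.
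\end{proof}

\begin{proof}[Proof of Corollary~\ref{whitehead}]
The knot $J$ has Alexander polynomial one. So it is topologically slice \cite{FQ}, and $\sigma(J)=0$. By \cite{MO}, we have
\[\Sigma(J)=S^3_{1/2}(T_{2,3}\#T_{2,3}).\]
The knot $T_{2,3}\#T_{2,3}$ has $V_0=1$, and each of its modules $A_s^{\red}$ has dimension at most one. By \eqref{half}, $d(\Sigma(J))=-2$ and $h(\Sigma(J))=1$.

Suppose that $\#^lJ$ bounds a null-homologous disk in $(\#^n(S^2\times S^2))^\circ$. As in the previous proof, the double branched cover is a spin filling of $\#^l\Sigma(J)$, with $\sigma=0$ and $b_2^+=2n$. Theorem~\ref{main} gives $0\le-l+4n$.
\end{proof}

\end{document}
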